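\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main1}{Theorem I}
\newtheorem*{main2}{Theorem II}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\L{\mathcal L}
\def\F{\mathcal F}
\def\W{\mathcal W}
\def\A{\mathcal A}
\def\T{\mathcal T}
\def\E{\mathcal E}
\def\1{\mathbf 1}
\def\eps{\varepsilon}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Form boundedness of operators of arbitrary order]
{Form boundedness of the general\\ differential operator of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the operators $\sum_{|\alpha|\le N}a_\alpha\partial^\alpha$ with distributional coefficients which are bounded from the Sobolev space of order $s$ to the Sobolev space of order $-t$ over $L^p(\R^n)$. The order $N$, the dimension $n$, the indices $s,t>0$ and the exponent $1<p<\infty$ are arbitrary, and the spaces may be homogeneous or inhomogeneous. For $p=2$ the trace inequalities in the criterion are reduced to tests over cubes. The case $N=2$, $s=t=1$, $p=2$ is a theorem of Maz'ya and Verbitsky.
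\end{abstract}

\maketitle

\section{Introduction}

A perturbation of $(-\Delta)^s$ by a differential operator with rough coefficients is usually defined through its quadratic form, and one first has to know whether this form is bounded on the energy space (see \cite{RS}, Sec.~X.2). For $s=1$ and perturbations of second order, Maz'ya and Verbitsky \cite{MV3} found necessary and sufficient conditions. They mention operators of higher order and $L^p$-inequalities as natural extensions.

In this paper we treat the general operator and its formal transpose,
$$
\L u=\sum_{|\alpha|\le N}a_\alpha\,\partial^\alpha u,\qquad
\tilde\L v=\sum_{|\alpha|\le N}(-\partial)^\alpha(a_\alpha v)=\sum_{|\alpha|\le N}\tilde a_\alpha\,\partial^\alpha v,
$$
where $a_\alpha\in D'(\R^n)$ are complex-valued and $n\ge1$. Fix $\eps=0$ (the homogeneous case) or $\eps=1$ (the inhomogeneous case), and put
$$
\Lambda=(\eps-\Delta)^{1/2},\qquad \|u\|_{s,p}=\|\Lambda^su\|_{L^p(\R^n)}.
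$$
Given $s,t>0$ and $1<p<\infty$, we determine all $\L$ such that
\begin{equation}\label{main}
|\langle\L u,v\rangle|\le C\,\|u\|_{s,p}\,\|v\|_{t,p'},\qquad u,v\in C_0^\infty(\R^n).
\end{equation}
Here $p'=p/(p-1)$, and the pairing is bilinear. For $p=2$, $s=t$ and $\eps=1$, this is relative form boundedness with respect to $(-\Delta)^s$.

Apart from \cite{MV3}, earlier criteria for \eqref{main} mostly concern potentials, that is, $N=0$. For $p=2$ they were obtained in \cite{MV1} ($s=t=1$), \cite{MV2} ($s=t=\frac12$), \cite{CFO}, \cite{CO} ($0<s=t<1$), and \cite{GL} ($s\ne t$, both less than $\frac n2$). For general exponents, \cite{BS} deals with the case where one of the two spaces is embedded in $L^\infty$. Differential operators between Sobolev spaces of nonnegative smoothness are studied in \cite{MSh}, Ch.~10.

To state the result we need some notation. Let $\bar\rho=\rho$ if $\eps=0$, and $\bar\rho=\min(\rho,1)$ if $\eps=1$. We call $\rho>0$ a \emph{scale} if $\bar\rho=\rho$. For $\kappa>0$, the Besov space $B^{-\kappa}_{\infty,\infty}$ (homogeneous if $\eps=0$) consists of the distributions $a$ such that, for some integer $m$,
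\begin{equation}\label{besov}
\big|\big\langle a,\phi\big(\tfrac{\cdot-x}{\rho}\big)\big\rangle\big|\le C\rho^{n-\kappa}\|\phi\|_{C^m}
\end{equation}
for all $\phi\in C_0^\infty(B_1(0))$, $x\in\R^n$ and scales $\rho$. We write $a=\Lambda^t\Gamma$ if $(1+|x|)^{-n-t}\Gamma\in L^1$ and $\langle a,v\rangle=\int\Gamma\,\Lambda^tv\,dx$ for $v\in C_0^\infty$. If $\eps=1$, then ${\rm BMO}$ stands for the local space ${\rm bmo}$, in which the means of $|\Gamma|$ over unit balls are also required to be bounded.

We say that $\L\in\mathcal C(s,t,p)$ if the following conditions hold.

\smallskip
(a) If $s<|\alpha|<s+t$, then $a_\alpha\in B^{|\alpha|-s-t}_{\infty,\infty}$. If $|\alpha|=s+t$, then $a_\alpha\in L^\infty$. If $|\alpha|>s+t$, then $a_\alpha=0$.

(b) If $|\alpha|=s$, then $a_\alpha=\Lambda^t\Gamma_\alpha$ with $\Gamma_\alpha\in{\rm BMO}$.

(c) If $|\alpha|<s$, then $a_\alpha=\Lambda^t\Gamma_\alpha$ with $\Gamma_\alpha\in L^p_{\rm loc}$, and for each integer $0\le k<s$ the operator $P_k=\sum_{|\alpha|=k}\Gamma_\alpha\partial^\alpha$ obeys the trace inequality
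\begin{equation}\label{trace}
\|P_ku\|_{L^p}\le C\,\|u\|_{s,p},\qquad u\in C_0^\infty(\R^n).
\end{equation}

\begin{main1}
Let $s,t>0$, $1<p<\infty$ and $\eps\in\{0,1\}$. Then \eqref{main} holds if and only if $\L\in\mathcal C(s,t,p)$ and $\tilde\L\in\mathcal C(t,s,p')$.
\end{main1}

For $k=0$, \eqref{trace} says that $|\Gamma_0|^p$ belongs to the class $\mathfrak M^{s,p}_+$ of admissible measures, defined by $\int|u|^p\,d\mu\le C\|u\|^p_{s,p}$. This class has well-known descriptions by capacities and by energy estimates (\cite{AH}, Ch.~7; \cite{KS}). No other trace inequality occurs when $N=0$, or when $s,t\le1$.

\begin{corollary}\label{pot}
A distribution $V$ satisfies $|\langle V,uv\rangle|\le C\|u\|_{s,p}\|v\|_{t,p'}$ if and only if $V=\Lambda^t\Gamma=\Lambda^s\tilde\Gamma$, where $|\Gamma|^p\in\mathfrak M_+^{s,p}$ and $|\tilde\Gamma|^{p'}\in\mathfrak M_+^{t,p'}$.
\end{corollary}

\begin{corollary}\label{second}
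Let $\L={\rm div}(A\nabla\,\cdot)+\vec b\cdot\nabla+V$, let $A^{\rm s}$ and $A^{\rm c}$ be the symmetric and skew-symmetric parts of $A$, and let ${\rm Div}$ be the row divergence. Then \eqref{main} holds with $s=t=1$ if and only if
$$
A^{\rm s}\in L^\infty,\quad \vec b-{\rm Div}\,A^{\rm c}\in\Lambda({\rm BMO})^n,\quad V=\Lambda\Gamma,\quad V-{\rm div}\,\vec b=\Lambda\tilde\Gamma,
$$
where $|\Gamma|^p\in\mathfrak M_+^{1,p}$ and $|\tilde\Gamma|^{p'}\in\mathfrak M_+^{1,p'}$.
\end{corollary}

For $p=2$, Corollary~\ref{second} is an equivalent form of the criterion of \cite{MV3}.

When $k\ge1$, the terms of $P_k$ may compensate for one another's size, and \eqref{trace} cannot be checked coefficient by coefficient (Sec.~\ref{S6}). For $p=2$ it can be checked on cubes. Put $\Gamma=(\Gamma_\alpha)_{|\alpha|=k}$ and $\Gamma\cdot\xi=\sum_{|\alpha|=k}\Gamma_\alpha\xi_\alpha$.

\begin{main2}
Let $p=2$, $0\le k<s$ and $\Gamma\in L^2_{\rm loc}$. Then \eqref{trace} holds if and only if
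\begin{equation}\label{ball}
\int_{B_\rho(x)}|\Gamma|^2\,dy\le C\rho^{\,n-2(s-k)}
\end{equation}
for all $x$ and all scales $\rho$, and
\begin{equation}\label{test}
\Big\|\Lambda^{-s}\sum_{|\alpha|=k}\partial^\alpha\big(\1_I\,\Gamma_\alpha\,\overline{\Gamma\cdot\xi}\,\big)\Big\|_{L^2}^2\le C\int_I|\Gamma\cdot\xi|^2\,dx
\end{equation}
for all cubes $I$ and all constant complex vectors $\xi$.
\end{main2}

The norm in \eqref{test} is defined by Plancherel's formula. For $k=0$ this is a test of Kerman--Sawyer type \cite{KS}. Theorems I and II together give an explicit form boundedness criterion for every $\L$ and every $s>0$. We show in Sec.~\ref{S6} that the $L^p$ analogue of Theorem II is false for $p>2$. We do not know whether it is true for $p<2$. Thus, for $p\ne2$ and $k\ge1$, we leave \eqref{trace} as it stands.

The main difficulty in Theorem I is the necessity of (c). Up to a bounded form, $\langle\L u,v\rangle$ is a sum of two paraproducts, one built from $\L$ and one from $\tilde\L$, as in the $T(1)$ theorem \cite{DJ} and its Sobolev versions (see \cite{DP}). Their boundedness is not determined by conditions on balls, and one has to prove that they cannot cancel. In \cite{MV3} the corresponding step uses a gauge transformation built from an equilibrium potential, which relies on the scalar nature of the trace inequality. We use instead a stopping time lemma, proved by induction on dimension (Sec.~\ref{S4}). It shows that triangular truncation in a wavelet basis preserves the boundedness of any differential operator. It also yields a maximal inequality that separates the different orders $k$. Related Hilbert space results for matrix weights were obtained by the Bellman function method in \cite{CT}; see also \cite{PPR}.

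Local necessary conditions are derived in Sec.~\ref{S3}. Theorem I is proved in Sec.~\ref{S5}, and Theorem II in Sec.~\ref{S6}. In Sec.~\ref{S7} we extend Theorem I to operators acting from the $L^p$ scale to the $L^q$ scale with $q>p$.

\section{Preliminaries}\label{S2}

Constants implicit in $\lesssim$ may depend on the fixed parameters and on the constants in the hypotheses, but not on test functions, cubes or points. Cubes are half-open, with sides parallel to the axes. We write $x_Q$ and $\ell(Q)$ for the center and side length of $Q$, and $m_E(f)$ for the mean of $f$ over $E$. Put $w_Q(y)=(1+|y-x_Q|/\ell(Q))^{-1}$. Fix an integer $m>n+s+t$, large enough to serve in \eqref{besov} whenever (a) is assumed.

Let $\mathcal D$ be the set of dyadic cubes whose side length is a scale. We use compactly supported Daubechies wavelets with $K$ continuous derivatives and $K$ vanishing moments, where $K$ is large compared with $n+N+m$. Each $Q\in\mathcal D$ carries $2^n-1$ wavelets. If $\eps=1$, each unit cube also carries a scaling function. We count cubes with these multiplicities and denote the functions by $\psi_Q$. The following facts are standard (\cite{FJW}, \cite{Me}).

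(W1) The functions $|Q|^{-1/2}\psi_Q$ form a real orthonormal basis of $L^2$. Each $\psi_Q$ is supported in the interior of a fixed dilate $Q^*\supset3Q$ of $Q$, and $|\partial^\gamma\psi_Q|\lesssim\ell(Q)^{-|\gamma|}$ for $|\gamma|\le K$.

(W2) Let $\W$ be the space of finite sums $u=\sum u_Q\psi_Q$. For $|s|\le m$ and $1<p<\infty$, the space $\Lambda^s\W$ is dense in $L^p$, and
$$
\|u\|_{s,p}\simeq\Big\|\Big(\sum_Q|u_Q|^2\ell(Q)^{-2s}\1_Q\Big)^{1/2}\Big\|_{L^p}.
$$

(W3) Put $D_ju=\sum_{\ell(R)=2^{-j}}u_R\psi_R$ and $S_j=\sum_{i<j}D_i$. Unless it is zero, $S_j$ is the orthogonal projection onto the space $\mathcal V_j$ spanned by the translates of the scaling function at scale $2^{-j}$. Its kernel is supported where $|x-y|\lesssim2^{-j}$, has $x$-derivatives of order $l\le K$ bounded by $C2^{j(n+l)}$, and reproduces polynomials of degree less than $K$. For $u\in C_0^\infty$, the sums $\sum_{|j|\le J}D_ju\in\W$ have norms $\lesssim\|u\|_{s,p}$ and converge to $u$ uniformly, together with their derivatives of order less than $K$.

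Suppose that the $a_\alpha$ are distributions of order at most $m$. Then \eqref{main} is equivalent to the same inequality on $\W\times\W$. In one direction one mollifies, and in the other one applies (W3) first to $u$ and then to $v$. The same remark applies to \eqref{trace}.

Let $\phi\in C^m$ be supported in $Q^*$, and put
$$
\|\phi\|_Q=\max_{|\gamma|\le m}\ell(Q)^{|\gamma|}\sup_{Q^*}|\partial^\gamma\phi|,\qquad\theta_Q=\ell(Q)^t\Lambda^t\psi_Q.
$$
Then
\begin{equation}\label{decay}
\ell(Q)^t|\Lambda^t\phi|\lesssim\|\phi\|_Q\,w_Q^{n+t},\qquad|\theta_Q|+\ell(Q)|\nabla\theta_Q|\lesssim w_Q^{2n+3}.
\end{equation}
Indeed, rescaling turns $\ell(Q)^t\Lambda^t$ into $(\lambda-\Delta)^{t/2}$ with $0\le\lambda\le1$, whose kernel is $O(|y|^{-n-t})$ off the origin. For the second estimate, integrate by parts in the Fourier integral, and note that the Fourier transform of the rescaled $\psi_Q$ vanishes to order $K$ at the origin unless $\lambda=1$. Also, $\int\theta_Q=0$ unless $\eps=\ell(Q)=1$.

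For $\sigma\ge0$, let $M_\sigma h(x)=\sup_{\rho>0}\bar\rho^{\,\sigma}m_{B_\rho(x)}(|h|)$ and $M=M_0$. For $\sigma>0$, the Morrey space $\mathcal M^{p,\sigma}$ is defined by the condition $m_{B_\rho(x)}(|G|^p)\lesssim\bar\rho^{\,-\sigma p}$ for all balls. It suffices to check this when $\rho$ is a scale. The first part of the next lemma combines results of \cite{CF} and \cite{Sa}.

\begin{lemma}\label{morrey}
Let $G\in\mathcal M^{p,\sigma}$ and $\lambda_R=\ell(R)^\sigma m_{R^*}(|G|)$. Then
$$
\|MG\cdot M_\sigma h\|_{L^p}\lesssim\|h\|_{L^p},\qquad\sum_{R\in\mathcal D}\lambda_R|R|\inf_Rf\lesssim\int f\,dx\quad(f\ge0).
$$
\end{lemma}

\begin{proof}
We have $MG\in\mathcal M^{p,\sigma}$. Indeed, on $B=B_\rho(x)$ the maximal theorem applies to $G\1_{2B}$, and the rest of $G$ contributes $O(\bar\rho^{\,-\sigma})$. Next, with $f=(Mh)^p$,
$$
M_\sigma h(x)^p\lesssim\sup_{x\in R\in\mathcal D}\ell(R)^{\sigma p}\inf_Rf\le\int_0^\infty\sum_{R\in\mathcal R_\tau}\ell(R)^{\sigma p}\1_R(x)\,d\tau,
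$$
where $\mathcal R_\tau$ consists of the maximal cubes of $\mathcal D$ contained in $\{f>\tau\}$. Integration against $(MG)^p$ gives at most $C\int_0^\infty|\{f>\tau\}|\,d\tau\lesssim\|h\|^p_{L^p}$.

For $Q\in\mathcal D$, summation over generations gives
$$
\sum_{R\subseteq Q}\lambda_R|R|\lesssim\ell(Q)^\sigma\int_{Q^*}|G|\lesssim|Q|.
$$
Applying this to the maximal cubes in $\{f>\tau\}$ and integrating in $\tau$, we get the second inequality.
\end{proof}

\section{Local conditions on the coefficients}\label{S3}

We introduce a weaker version of (c).

\smallskip
(c$_0$) If $|\alpha|<s$, then $a_\alpha=\Lambda^t\Gamma_\alpha$ with $\Gamma_\alpha\in\mathcal M^{p,s-|\alpha|}$.

\begin{proposition}\label{local}
Inequality \eqref{main} implies {\rm(a)}, {\rm(b)} and {\rm(c$_0$)}. Moreover, {\rm(c)} implies {\rm(c$_0$)}.
\end{proposition}

\begin{proof}
Let $B=B_\rho(x_0)$, where $\rho$ is a scale, and put $y=x-x_0$. Take $\eta\in C_0^\infty$ equal to $1$ on $B_1(0)$, and let $u_\gamma=y^\gamma\eta(y/\rho)$. Then
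\begin{equation}\label{poly}
\|u_\gamma\|_{s,p}\lesssim\rho^{|\gamma|-s+n/p}.
\end{equation}
If $|\alpha|=k$, then $P_ku_\alpha=\alpha!\,\Gamma_\alpha$ on $B$. Hence (c) implies (c$_0$).

Assume \eqref{main}. On $B$ we have
$$
\alpha!\,a_\alpha=\sum_{\gamma\le\alpha}\binom\alpha\gamma(-y)^{\alpha-\gamma}\L u_\gamma .
$$
For $v\in C_0^\infty(B)$ we also have $\|y^\beta v\|_{t,p'}\lesssim\rho^{|\beta|}\|v\|_{t,p'}$. This follows by scaling, because the norms $\|(\lambda-\Delta)^{t/2}v\|_{L^{p'}}$, $0\le\lambda\le1$, are uniformly equivalent on $C_0^\infty(B_1(0))$. Writing $a=a_\alpha$ and $\sigma=s-|\alpha|$, we obtain
\begin{equation}\label{loc}
|\langle a,v\rangle|\lesssim\rho^{n/p-\sigma}\|v\|_{t,p'},\qquad v\in C_0^\infty(B).
\end{equation}
In particular, \eqref{besov} holds with $\kappa=\sigma+t$. If $\kappa=0$, the mollifications of $a$ are uniformly bounded, and if $\kappa<0$, they tend to zero. This proves (a).

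Let $\sigma\ge0$. By \eqref{loc} and a partition of unity at scale $\rho$, the distribution $a$ is tempered, and
\begin{equation}\label{smooth}
\|\Phi(\rho D)a\|_{L^\infty}\lesssim\rho^{-\sigma-t}
\end{equation}
uniformly for $\Phi$ in bounded subsets of the Schwartz class. Take a radial $\chi\in C_0^\infty$ equal to $1$ near the origin, and put
$$
\Gamma^\rho=\Lambda^{-t}(1-\chi(\rho D))a.
$$
For $g\in C_0^\infty(B)$, let $v=\Lambda^{-t}(1-\chi(\rho D))g$. After rescaling to $\rho=1$, Mikhlin's theorem gives $\|(1-\Delta)^{t/2}v\|_{L^{p'}}\lesssim\|g\|_{L^{p'}}$. Outside $2B$, the function $v$ and its derivatives decay rapidly, with bounds $\lesssim\|g\|_{L^1}$. So \eqref{loc} and a partition of unity give $|\langle\Gamma^\rho,g\rangle|\lesssim\rho^{n/p-\sigma}\|g\|_{L^{p'}}$. Together with \eqref{smooth}, this yields
\begin{equation}\label{pieces}
m_B(|\Gamma^\rho|^p)^{1/p}\lesssim\rho^{-\sigma},\qquad|\Gamma^{2\rho}-\Gamma^\rho|+\rho\,|\nabla(\Gamma^{2\rho}-\Gamma^\rho)|\lesssim\rho^{-\sigma}.
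\end{equation}

If $\eps=1$, put $\Gamma=\Lambda^{-t}a$. Then $\Gamma-\Gamma^1$ and its gradient are bounded, by \eqref{smooth}. If $\eps=0$, put
$$
\Gamma=\Gamma^1+\sum_{i\ge0}\big(\Gamma^{2^{i+1}}-\Gamma^{2^i}\big),
$$
where for $\sigma=0$ we subtract from each term of the series its value at the origin. The partial sums of the series are $O(\log(2+|x|))$. Moreover, $\int\Lambda^tv=0$ for $v\in C_0^\infty$, and $\Lambda^t\Gamma^\rho=a-\chi(\rho D)a\to a$ as $\rho\to\infty$, by \eqref{smooth}. Hence $a=\Lambda^t\Gamma$.

In both cases, for every dyadic scale $\rho$, \eqref{pieces} shows that $\Gamma-\Gamma^\rho=O(\rho^{-\sigma})$ if $\sigma>0$, and $\nabla(\Gamma-\Gamma^\rho)=O(\rho^{-1})$ if $\sigma=0$. The first estimate in \eqref{pieces} now gives (c$_0$) and (b).
\end{proof}

Suppose that (a), (b) and (c$_0$) hold. Fix $\alpha$, let $\sigma=s-|\alpha|$, and put
$$
\omega_j=2^{j\sigma}\quad(\sigma\le0),\qquad\omega_j=\min(2^{j\sigma},M\Gamma_\alpha)\quad(\sigma>0).
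$$
Let $x\in Q\in\mathcal D$ and $\ell(Q)=2^{-j}$. For $\sigma>0$ and $\delta>0$, summation over annuli gives
\begin{equation}\label{tail}
|Q|^{-1}\int|\Gamma_\alpha|\,w_Q^{n+\delta}\,dy\lesssim\omega_j(x).
\end{equation}
For every $\sigma$ and every $\phi\in C^m$ supported in $Q^*$,
\begin{equation}\label{bump}
\ell(Q)^t|Q|^{-1}|\langle a_\alpha,\phi\rangle|\lesssim\omega_j(x)\,\|\phi\|_Q .
\end{equation}
For $\sigma<0$ this is (a). For $\sigma>0$ it follows from \eqref{decay} and \eqref{tail}. For $\sigma=0$, apply \eqref{decay} to $\Gamma_\alpha-m_Q(\Gamma_\alpha)$. The constant $m_Q(\Gamma_\alpha)$ contributes nothing if $\eps=0$, and contributes $O(\ell(Q)^t\log(2/\ell(Q)))\|\phi\|_Q$ if $\eps=1$. In particular, every $a_\alpha$ has order at most $m$.

\section{Triangular truncation of a differential operator}\label{S4}

Let $\T$ be a finite collection of cubes, any two of which are nested or disjoint. For each $I\in\T$, let $f_I$ be a function on $\R^n$ vanishing outside $I$. Put
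$$
F_I=\sum_{J\in\T,\ J\supseteq I}f_J,\qquad f_\A=\sum_{J\in\A}f_J\quad(\A\subseteq\T).
$$
The following lemma is the key step. We need it for $Z=\{0\}$; the space $Z$ serves the induction.

\begin{lemma}\label{tree}
Let $Z$ be a linear space of functions. Suppose that, for each $I\in\T$, the restrictions to $I$ of the functions $f_J$, $J\supseteq I$, span a space of dimension at most $r$ modulo $Z|_I$. Then there are families $\mathfrak A_1,\dots,\mathfrak A_r$, each consisting of pairwise disjoint subsets of $\T$, such that for every $I\in\T$
\begin{equation}\label{rep}
F_I\equiv\sum_\A c_\A f_\A\quad\text{on $I$ modulo $Z$},\qquad\sum_\A|c_\A|\le C_r=2(3^r-1).
\end{equation}
Here the coefficients depend on $I$, and the sums run over sets $\A\in\bigcup_\nu\mathfrak A_\nu$ which contain no cube strictly inside $I$.
\end{lemma}

\begin{proof}
The case $r=0$ is trivial. Assume the lemma for $r-1$. We select stopping cubes, beginning with the maximal cubes of $\T$. Given a stopping cube $T$, let
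$$
\T_T=\{I\in\T:\ I\subsetneq T,\ \ F_T|_I\notin Z|_I\}.
$$
If $I\in\T_T$, then every $J\in\T$ with $I\subseteq J\subsetneq T$ is in $\T_T$. For $I\in\T_T$, replacing $Z$ by $Z+\C F_T$ lowers the dimension in the hypothesis by one. The induction hypothesis, applied to $\T_T$, therefore gives families $\mathfrak A^T_1,\dots,\mathfrak A^T_{r-1}$ and numbers $\beta_I$ such that
\begin{equation}\label{ind}
F_I-F_T\equiv\beta_IF_T+G_I\quad\text{on $I$ modulo $Z$},\qquad I\in\T_T.
\end{equation}
Here $G_I$ is a sum as in \eqref{rep}, with constant $C_{r-1}$.

The next stopping cubes are the maximal $S\in\T$, $S\subsetneq T$, for which either $S\notin\T_T$ or $|\beta_S|>1$. Let $\E_T$ consist of the cubes $I\in\T$, $I\subsetneq T$, that are not strictly inside any such $S$. The sets $\E_T$, together with the singletons formed by the maximal cubes, partition $\T$. We take this partition as $\mathfrak A_r$. For $\nu<r$, let $\mathfrak A_\nu$ consist of all sets $\A\cap\E_T$, where $T$ is a stopping cube and $\A\in\mathfrak A_\nu^T$. These sets are pairwise disjoint.

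Let $I\in\E_T\cap\T_T$, and let $\A$ occur in $G_I$. The members of $\A$ that meet $I$ contain $I$, and so belong to $\E_T$. Thus, on $I$, we may replace $\A$ by $\A\cap\E_T$ in $G_I$.

We claim that \eqref{rep} holds for stopping cubes with constant $2+C_{r-1}$. For a maximal cube $T$ we have $F_T=f_{\{T\}}$. Let $S$ be a stopping cube selected from $T$. Then $\E_T$ contains no cube strictly inside $S$, and $F_S-F_T=f_{\E_T}$ on $S$. If $S\notin\T_T$, then $F_S\equiv f_{\E_T}$ on $S$. Otherwise $|\beta_S|>1$, and solving \eqref{ind} for $F_T$ gives
$$
F_S\equiv f_{\E_T}+\beta_S^{-1}(f_{\E_T}-G_S)\quad\text{on }S.
$$
This proves the claim.

Any other cube $I$ lies in some $\E_T\cap\T_T$ and has $|\beta_I|\le1$. Then $F_I\equiv(1+\beta_I)F_T+G_I$ on $I$. Inserting the representation of $F_T$, we obtain \eqref{rep} with constant $2(2+C_{r-1})+C_{r-1}=C_r$.
\end{proof}

There are $3^n$ shifted dyadic grids such that every cube $Q$ lies in a cube $I$ of one of them, with $3\ell(Q)<\ell(I)\le6\ell(Q)$ (see \cite{HLP}). Apply this to $3R^*$ for $R\in\mathcal D$. We obtain a cube $I(R)\supset3R^*$ with $\ell(I(R))=2^{j_0}\ell(R)$, where $j_0$ is independent of $R$. Accordingly, every $u\in\W$ splits into $3^n$ partial sums of its wavelet expansion, each of the form
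\begin{equation}\label{split}
\sum_{I\in\T}f_I,\qquad f_I=\sum_{R:\ I(R)=I}u_R\psi_R,
\end{equation}
where $\T$ is a finite subset of one grid.

\begin{proposition}\label{random}
For every $u\in\W$ there is a bounded number of random functions $u^\nu$, obtained by multiplying the wavelet coefficients of $u$ by $0$ or $\pm1$, with the following property. Let $Q\in\mathcal D$, $\ell(Q)=2^{-j}$, and let $\lambda$ be a linear functional on $\W$ that depends only on restrictions to $Q^*$. Then
$$
|\lambda(S_ju)|\lesssim\sum_\nu\mathbb E\,|\lambda(u^\nu)|.
$$
The functions $u^\nu$ and the constant are independent of $Q$ and $\lambda$.
\end{proposition}

\begin{proof}
We may assume that $u$ has the form \eqref{split}. If $\ell(I)=2^{j_0-i}$, then $f_J\in\mathcal V_{i+1}$ for all $J\supseteq I$. The dimension of $\mathcal V_{i+1}|_I$ is bounded by a number $r$ independent of $I$, since the scaling function has compact support. Apply Lemma~\ref{tree} with $Z=\{0\}$, and put $u^\nu=\sum_{\A\in\mathfrak A_\nu}\pm f_\A$ with independent random signs.

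Consider the cubes $R$ with $u_R\ne0$, $\ell(R)>\ell(Q)$ and $R^*\cap Q^*\ne\emptyset$. If there are none, then $\lambda(S_ju)=0$. Each such $R$ satisfies $Q^*\subset3R^*\subset I(R)$, so the cubes $I(R)$ are nested. Let $I$ be the smallest of them. Then $F_I$ contains all terms of $S_ju$ that are nonzero on $Q^*$, and it contains no term with $\ell(R)\le\ell(Q)$. Hence $S_ju=F_I$ on $Q^*$. By \eqref{rep},
$$
|\lambda(S_ju)|\le C_r\max_\nu\max_{\A\in\mathfrak A_\nu}|\lambda(f_\A)|\le C_r\sum_\nu\mathbb E\,|\lambda(u^\nu)|.\qedhere
$$
\end{proof}

For $u,v\in\W$, write $\F(u,v)=\langle\L u,v\rangle$. Split the sum
$$
\F(u,v)=\sum_{R,Q}u_Rv_Q\,\F(\psi_R,\psi_Q)
$$
into three parts $\F^+$, $\F^0$ and $\F^-$, according as $\ell(R)>\ell(Q)$, $\ell(R)=\ell(Q)$ or $\ell(R)<\ell(Q)$.

\begin{corollary}\label{sep}
Let $1<p,q<\infty$.

{\rm(i)} If $|\F(u,v)|\lesssim\|u\|_{s,p}\|v\|_{t,q'}$ on $\W\times\W$, then $\F^+$ obeys the same estimate.

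{\rm(ii)} Let $P$ be a differential operator of order at most $N$ with measurable coefficients. If $\|Pu\|_{L^q}\lesssim\|u\|_{s,p}$ on $\W$, then $\|\sup_j|PS_ju|\,\|_{L^q}\lesssim\|u\|_{s,p}$ on $\W$.
\end{corollary}

\begin{proof}
By (W2), $\|u^\nu\|_{s,p}\lesssim\|u\|_{s,p}$. Proposition~\ref{random} with $\lambda=\F(\cdot,\psi_Q)$ gives
$$
|\F^+(u,v)|\lesssim\sum_\nu\mathbb E\sum_Q|v_Q|\,|\F(u^\nu,\psi_Q)|.
$$
The inner sum equals $\F(u^\nu,v')$ for some $v'$ with $|v'_Q|=|v_Q|$. This proves (i). Taking $\lambda(f)=Pf(x)$ and $Q\ni x$, we get $\sup_j|PS_ju|\lesssim\sum_\nu\mathbb E|Pu^\nu|$, which proves (ii).
\end{proof}

\section{The form boundedness criterion}\label{S5}

For $u\in\W$, put
$$
c_R=|u_R|\,\ell(R)^{-s},\qquad h_i=\Big(\sum_{\ell(R)=2^{-i}}c_R^2\1_R\Big)^{1/2},\qquad h=\Big(\sum_ih_i^2\Big)^{1/2}.
$$
Then $\|h\|_{L^p}\simeq\|u\|_{s,p}$. Let $d_i(x)=\sup_{\rho\ge2^{-i}}m_{B_\rho(x)}(h_i)$. By (W1), for all $x,y$, $|\gamma|\le K$ and $\sigma>0$,
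\begin{gather}
|\partial^\gamma D_iu(y)|\lesssim2^{i(|\gamma|-s)}(1+2^i|x-y|)^n\,d_i(x),\label{point}\\
d_i\le Mh_i\le Mh,\qquad d_i\le2^{i\sigma}M_\sigma h.\label{di}
\end{gather}

We call a sequence $z_Q$, depending on $u$, \emph{negligible} if
$$
\Big\|\Big(\sum_Q|z_Q|^2\1_Q\Big)^{1/2}\Big\|_{L^p}\lesssim\|u\|_{s,p}.
$$
For such a sequence, (W2) and H\"older's inequality give
\begin{equation}\label{dual}
\sum_Q|Q|\,\ell(Q)^{-t}|v_Q|\,|z_Q|\lesssim\|u\|_{s,p}\|v\|_{t,p'}.
\end{equation}
By the Fefferman--Stein vector-valued maximal inequality (\cite{St}, Ch.~II), $z_Q$ is negligible if, for some $\delta>0$,
\begin{equation}\label{FS}
|z_Q|\lesssim\sum_i2^{-\delta|i-j|}Mh_i(x)\qquad\text{for }x\in Q,\ \ \ell(Q)=2^{-j}.
\end{equation}

\begin{proposition}\label{para}
Suppose that $\L$ obeys {\rm(a)}, {\rm(b)} and {\rm(c$_0$)}, and let $P=\sum_{k<s}P_k$. Then, for $u,v\in\W$,
$$
|\F^0(u,v)|+\Big|\F^+(u,v)-\int Pu\;\Lambda^tv\,dx\Big|\lesssim\|u\|_{s,p}\|v\|_{t,p'}.
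$$
\end{proposition}

\begin{proof}
Fix $\alpha$, and put $\sigma=s-|\alpha|$ and $\Gamma=\Gamma_\alpha$. Throughout, $\ell(Q)=2^{-j}$ and $x$ is any point of $Q$. Write
$$
[f]_Q=\ell(Q)^t|Q|^{-1}\langle a_\alpha,f\psi_Q\rangle,\qquad g_j=\partial^\alpha S_ju.
$$
The term $a_\alpha\partial^\alpha$ contributes $\sum_Q|Q|\ell(Q)^{-t}v_Qz_Q$ to $\F^0$ with $z_Q=[\partial^\alpha D_ju]_Q$, and to $\F^+$ with $z_Q=[g_j]_Q$.

\emph{Step 1: the diagonal, and $\sigma<0$.} By \eqref{bump} and \eqref{point},
$$
|[\partial^\alpha D_iu]_Q|\lesssim2^{(j-i)\sigma}d_i(x),\qquad i\le j.
$$
Taking $i=j$ and using \eqref{FS}, we get the bound for $\F^0$. Summing over $i<j$, we see that $[g_j]_Q$ is negligible when $\sigma<0$.

\emph{Step 2: freezing $g_j$.} Let $\sigma\ge0$, and put
$$
b_Q=[1]_Q=|Q|^{-1}\int\Gamma\theta_Q\,dy,\qquad e_j=\sum_{i<j}2^{i-j}2^{-i\sigma}d_i .
$$
By \eqref{point} and the mean value theorem,
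\begin{equation}\label{osc}
|g_j(y)-g_j(x_Q)|\lesssim w_Q(y)^{-n-1}e_j(x),\qquad y\in\R^n.
\end{equation}
Likewise, $\|(g_j-g_j(x_Q))\psi_Q\|_Q\lesssim e_j(x)$. Hence \eqref{bump} gives
\begin{equation}\label{freeze}
[g_j]_Q=b_Q\,g_j(x_Q)+O(\omega_j(x)e_j(x)).
\end{equation}

The error is negligible. For $\sigma=0$ this follows from \eqref{FS}. For $\sigma>0$ we split the sum at a critical scale, as in Hedberg's inequality \cite{H}. Put $\tau=M\Gamma(x)$ and $\delta=\min(1,1/(2\sigma))$. Since $\omega_j\le\tau$ and $\omega_j\le\tau^{1-\delta}2^{j\sigma\delta}$, we have
$$
\sum_{j>i}2^{i-j}\omega_j\lesssim\min(\tau,\ \tau^{1-\delta}2^{i\sigma\delta}).
$$
By \eqref{di},
$$
\sum_j\omega_je_j\lesssim M_\sigma h\sum_{2^{i\sigma}\le\tau}\tau^{1-\delta}2^{i\sigma\delta}+Mh\sum_{2^{i\sigma}>\tau}\tau\,2^{-i\sigma}\lesssim M\Gamma\cdot M_\sigma h+Mh.
$$
Lemma~\ref{morrey} bounds the $L^p$ norm of the right-hand side by $C\|h\|_{L^p}$.

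\emph{Step 3: $\sigma=0$.} We use two classical facts. First, the coefficients of a ${\rm BMO}$ function against molecules of mean zero, such as $\theta_Q$ in \eqref{decay}, satisfy the Carleson condition $\sum_{Q\subseteq R}|b_Q|^2|Q|\lesssim|R|$ (\cite{St}, Ch.~IV; \cite{Me}). Unit cubes in the case $\eps=1$ do no harm, since $|b_Q|\lesssim1$ by \eqref{bump}. Second, this condition implies the dyadic paraproduct estimate \cite{P}
$$
\Big\|\Big(\sum_Q|b_Q\,m_Q(f)|^2\1_Q\Big)^{1/2}\Big\|_{L^p}\lesssim\|f\|_{L^p}.
$$
Now $\partial^\alpha S_j$ annihilates polynomials of degree less than $s=|\alpha|$. By (W3) and Poincar\'e's inequality, $|g_j(x_Q)|\lesssim m_Q(f)$ with $f=M(|\nabla^su|)$. Since $\|f\|_{L^p}\lesssim\|u\|_{s,p}$, the sequence $b_Qg_j(x_Q)$ is negligible. Hence so is $[g_j]_Q$.

\emph{Step 4: $\sigma>0$.} By \eqref{decay}, \eqref{tail} and \eqref{osc}, the right-hand side of \eqref{freeze} also represents $|Q|^{-1}\int\Gamma g_j\theta_Q\,dy$. So this quantity differs from $[g_j]_Q$ by a negligible sequence. On the other hand,
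$$
\int\Gamma\,\partial^\alpha u\;\Lambda^tv\,dy=\sum_Q\ell(Q)^{-t}v_Q\int\Gamma\,\partial^\alpha u\;\theta_Q\,dy .
$$
It remains to bound $\sum_Q|Q|\ell(Q)^{-t}v_Qz_Q$, where
$$
z_Q=|Q|^{-1}\sum_{\ell(R)\le\ell(Q)}\int\varphi_R\theta_Q\,dy,\qquad\varphi_R=u_R\,\Gamma\,\partial^\alpha\psi_R .
$$
We have $\|\varphi_R\|_{L^1}\lesssim c_R\lambda_R|R|$, where $\lambda_R=\ell(R)^\sigma m_{R^*}(|\Gamma|)\lesssim1$. Let $\zeta_R$ be a fixed smooth bump rescaled to $R$, supported in $R$, with $\int\zeta_R=|R|$. Put $\mu_R=|R|^{-1}\int\varphi_R$ and $H=\sum_R\mu_R\zeta_R$. By Lemma~\ref{morrey}, for $g\in L^{p'}$,
$$
\int|Hg|\,dy\lesssim\sum_R\lambda_R|R|\inf_R(h\,Mg)\lesssim\int h\,Mg\,dy .
$$
Thus $\|H\|_{L^p}\lesssim\|u\|_{s,p}$, so the form $\int H\Lambda^tv\,dy$ is bounded. We may therefore replace $z_Q$ by $z_Q-|Q|^{-1}\int H\theta_Q\,dy$, which equals
$$
\sum_{\ell(R)\le\ell(Q)}\frac1{|Q|}\int(\varphi_R-\mu_R\zeta_R)\,\theta_Q\,dy-\sum_{\ell(R)>\ell(Q)}\frac{\mu_R}{|Q|}\int\zeta_R\,\theta_Q\,dy .
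$$
In the first sum, $\varphi_R-\mu_R\zeta_R$ has mean zero and is supported in $R^*$. In the second, $\theta_Q$ has mean zero. By \eqref{decay}, the terms are bounded, respectively, by constant multiples of
$$
c_R\,\frac{|R|}{|Q|}\,\frac{\ell(R)}{\ell(Q)}\,w_Q(x_R)^{n+1}\qquad\text{and}\qquad c_R\,\frac{\ell(Q)}{\ell(R)}\,w_R(x_Q)^{n+1}.
$$
In either case the sum over $\ell(R)=2^{-i}$ is at most $C2^{-|i-j|}Mh_i(x)$. Now \eqref{FS} and \eqref{dual} complete the proof.
\end{proof}

The last lemma separates the terms of different orders in $P$.

\begin{lemma}\label{orders}
Assume {\rm(c$_0$)}. For each $u\in\W$ there is $\Psi$ with $\|\Psi\|_{L^p}\lesssim\|u\|_{s,p}$ such that
$$
|P_ku|\le2\sup_j|PS_ju|+C\Psi\quad\text{a.e.},\qquad0\le k<s.
$$
\end{lemma}

\begin{proof}
Put $G_k=\sum_{|\alpha|=k}|\Gamma_\alpha|$ and $\Psi=\sum_{k<s}G_k\,M_{s-k}h$. The bound for $\Psi$ follows from Lemma~\ref{morrey}. Fix a point at which the $G_k$ are finite and not all zero. By \eqref{point} and \eqref{di},
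$$
|P_lD_ju|\lesssim G_l2^{j(l-s)}d_j,\qquad G_k2^{j(k-s)}d_j\le\Psi .
$$
Let $J_k$ be the set of integers $j$ for which $k$ is the smallest index maximizing $G_k2^{jk}$. This index is nondecreasing in $j$, so the sets $J_k$ are intervals that partition $\mathbb Z$. For $l\ne k$ and $j\in J_k$, the ratios $G_l2^{jl}/(G_k2^{jk})$ are at most $1$, and they form a geometric progression with quotient $2^{l-k}$. Their sum is therefore at most $2$, and $\sum_{j\in J_k}|P_lD_ju|\lesssim\Psi$. Consequently,
$$
P_ku-\sum_{j\in J_k}PD_ju=\sum_{l\ne k}\Big(\sum_{j\in J_l}P_kD_ju-\sum_{j\in J_k}P_lD_ju\Big)=O(\Psi).
$$
Since $J_k$ is an interval, $|\sum_{j\in J_k}PD_ju|\le2\sup_j|PS_ju|$.
\end{proof}

\begin{proof}[Proof of Theorem I]
Let $\L\in\mathcal C(s,t,p)$ and $\tilde\L\in\mathcal C(t,s,p')$. By Proposition~\ref{local}, we may apply Proposition~\ref{para} to both operators. By \eqref{trace} and H\"older's inequality, $\F^0$ and $\F^+$ are bounded. The form $\F^-(u,v)$ is the form $\F^+$ of $\tilde\L$, evaluated at $(v,u)$, so it is bounded too. Thus \eqref{main} holds on $\W\times\W$, and hence for $u,v\in C_0^\infty$.

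Conversely, assume \eqref{main}. Proposition~\ref{local} gives (a), (b) and (c$_0$). By Corollary~\ref{sep}(i), $\F^+$ is bounded. By Proposition~\ref{para}, so is $\int Pu\,\Lambda^tv\,dx$. Since $\Lambda^t\W$ is dense in $L^{p'}$, it follows that $\|Pu\|_{L^p}\lesssim\|u\|_{s,p}$ on $\W$. Corollary~\ref{sep}(ii) and Lemma~\ref{orders} now give \eqref{trace} for each $k<s$. Hence $\L\in\mathcal C(s,t,p)$. Interchanging $u$ and $v$, we get $\tilde\L\in\mathcal C(t,s,p')$.
\end{proof}

Corollary~\ref{pot} is the case $N=0$. In Corollary~\ref{second}, condition (a) says that $A^{\rm s}\in L^\infty$. The form of ${\rm div}(A^{\rm s}\nabla\,\cdot)$ is then bounded and can be subtracted. What remains is $\vec b_1\cdot\nabla+V$ with $\vec b_1=\vec b-{\rm Div}\,A^{\rm c}$. Its transpose is $-\vec b_1\cdot\nabla+V-{\rm div}\,\vec b$, and Theorem I applies.

\section{A test over cubes}\label{S6}

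We use the following theorem of Culiuc and Treil (\cite{CT}, Theorem 1.1). Let $W$ be a locally integrable function with values in the positive semidefinite $d\times d$ matrices, and put $W(I)=\int_IW\,dx$. Let $A_I$ be positive semidefinite matrices indexed by a dyadic grid. If $\sum_{I\subseteq J}W(I)A_IW(I)\le C\,W(J)$ for all $J$ in the grid, then
\begin{equation}\label{CT}
\sum_I\Big|A_I^{1/2}\int_IWf\,dx\Big|^2\le c(d)\,C\int f^*Wf\,dx .
\end{equation}

\begin{proof}[Proof of Theorem II]
Let $(\cdot,\cdot)$ denote the inner product of $L^2$. By duality, \eqref{test} is equivalent to
\begin{equation}\label{test2}
|(P_ku,\1_I\Gamma\cdot\xi)|\lesssim\|u\|_{s,2}\,\|\Gamma\cdot\xi\|_{L^2(I)}
\end{equation}
for $u\in C_0^\infty$, and then \eqref{test2} holds for $u\in\W$ as well. So \eqref{test} is necessary. The necessity of \eqref{ball} was shown in the proof of Proposition~\ref{local}.

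For sufficiency we may take $u=\sum f_I$ as in \eqref{split}, with all $f_I\ne0$. Put $\nu_I=\|f_I\|_{s,2}$, so that $\sum\nu_I^2\simeq\|u\|^2_{s,2}$. All cubes below belong to the same grid. Let $E_I$ be the orthogonal projection of $L^2$ onto the space $\{\1_I\Gamma\cdot\xi\}$. Put $\Delta_J=\sum_{J'}E_{J'}-E_J$, where $J'$ runs over the children of $J$. The $\Delta_J$ are mutually orthogonal projections. Since $\nabla^kf_I$ is uniformly continuous, for $g\in L^2$ we have
\begin{equation}\label{mart}
(P_kf_I,g)=(P_kf_I,E_Ig)+\sum_{J\subseteq I}(\Delta_JP_kf_I,\Delta_Jg).
\end{equation}

The projection $\Delta_J$ annihilates $\1_J\Gamma\cdot\xi$, and $|\nabla^{k+1}f_I|\lesssim\nu_I\,\ell(I)^{s-k-1-n/2}$. Subtracting the value of $\nabla^kf_I$ at $x_J$ and using \eqref{ball}, we find
$$
\sum_{J\subseteq I,\ \ell(J)=2^{-i}\ell(I)}\|\Delta_JP_kf_I\|_{L^2}^2\lesssim4^{-i}\nu_I^2\,\ell(I)^{2(s-k)-n}\int_I|\Gamma|^2\,dx\lesssim4^{-i}\nu_I^2 .
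$$
For fixed $i$, each $J$ determines $I$. By the Cauchy--Schwarz inequality, the last terms in \eqref{mart}, summed over $I$, contribute at most $C\sum_i2^{-i}\|u\|_{s,2}\|g\|_{L^2}$.

For the remaining terms, regard $\Gamma$ as a column and put $W=\bar\Gamma\,\Gamma^T$, so that $\xi^*W\xi=|\Gamma\cdot\xi|^2$. Write $E_Ig=\1_I\Gamma\cdot\xi_I$. Then $W(I)\xi_I=\int_I\bar\Gamma g\,dx$. Define vectors $y_I$ by
$$
(P_kf_I,\Gamma\cdot\xi)=\nu_I\,\xi^*y_I .
$$
Apply \eqref{test2} on a cube $J$ to arbitrary linear combinations of the $f_I$ with $I\subseteq J$. By (W2), this gives
$$
\sum_{I\subseteq J}|\xi^*y_I|^2\lesssim\xi^*W(J)\,\xi .
$$
The vector $y_I$ is orthogonal to the kernel of $W(I)$, so $y_I=W(I)z_I$ for some $z_I$. Apply \eqref{CT} with $A_I=z_Iz_I^*$ for $I\in\T$ and $A_I=0$ otherwise, and with $f=\bar\Gamma g/|\Gamma|^2$ (zero where $\Gamma=0$). We obtain $\sum_I|\xi_I^*y_I|^2\lesssim\|g\|^2_{L^2}$. Hence
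$$
\sum_I|(P_kf_I,E_Ig)|=\sum_I\nu_I|\xi_I^*y_I|\lesssim\|u\|_{s,2}\|g\|_{L^2}.\qedhere
$$
\end{proof}

The next example shows that (c) cannot be split into conditions on single coefficients (compare \cite{MSh}, Sec.~10.1). It also shows that Theorem II does not extend to $p>2$. The $L^p$ analogue of \eqref{test2} is
\begin{equation}\label{testp}
\Big|\int_IP_ku\;|\Gamma\cdot\xi|^{p-2}\,\overline{\Gamma\cdot\xi}\,dx\Big|\lesssim\|u\|_{s,p}\,\|\Gamma\cdot\xi\|_{L^p(I)}^{p-1}.
\end{equation}

\begin{proposition}
Let $n=2$, $\eps=1$ and $s=1+1/p$. Let $P_1=G(x_2)\,\partial_1$ with $G\in L^p(\R)$.

{\rm(i)} If $p=2$, then \eqref{trace} holds for every $G$, but $|G|^2\notin\mathfrak M_+^{s-1,2}$ for some $G$.

{\rm(ii)} For every $G$, we have $G\in\mathcal M^{p,s-1}$ and \eqref{testp} holds. If $p>2$, then \eqref{trace} fails for some $G$.
\end{proposition}

\begin{proof}
By the uniform boundedness principle, \eqref{trace} holds for all $G$ if and only if $\sup_{x_2}\|\partial_1u(\cdot,x_2)\|_{L^p(\R)}\lesssim\|u\|_{s,p}$. The trace space on a line is $B^1_{p,p}(\R)$, which is contained in $W^{1,p}(\R)$ exactly when $p\le2$ (see \cite{T}). In the same way, $|G|^2\in\mathfrak M_+^{1/2,2}$ for all $G$ would give functions in $W^{1/2,2}(\R^2)$ a bounded trace in $L^2(\R)$, which is false.

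The Morrey bound is immediate. To check \eqref{testp}, let $I=[a,a+\ell)\times J$ and $\mu=\int_J|G|^p\,dx_2$. By Sobolev's theorem, $u$ is H\"older continuous of order $1/p'$ with constant $\lesssim\|u\|_{s,p}$. Integrating first in $x_1$, we get
$$
\Big|\int_I|G|^p\,\partial_1u\,dx\Big|\lesssim\mu\,\ell^{1/p'}\|u\|_{s,p}\le\|G\|_{L^p(\R)}\,(\mu\ell)^{1/p'}\|u\|_{s,p}.
$$
This is \eqref{testp}.
\end{proof}

Take $G$ as in (i), and let $a=\Lambda^{3/2}G$ and $\L=a\,\partial_1$. Then $\tilde\L=-\L$, so $\L$ is form bounded on $W^{3/2,2}(\R^2)$ by Theorem I. Yet, by Corollary~\ref{pot}, multiplication by $a$ does not map $W^{1/2,2}$ to $W^{-3/2,2}$.

\section{Two different exponents}\label{S7}

Let $1<p<q<\infty$ and $s_1=s-n/p+n/q$. We write $\L\in\mathcal C(s,t,p,q)$ if (a), (b) and (c) hold with $s_1$ and $q$ in place of $s$ and $p$, except that \eqref{trace} is replaced by
\begin{equation}\label{traceq}
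\|P_ku\|_{L^q}\le C\,\|u\|_{s,p},\qquad0\le k<s_1 .
\end{equation}

\begin{theorem}
Let $s,t>0$ and $1<p<q<\infty$. The inequality
$$
|\langle\L u,v\rangle|\le C\,\|u\|_{s,p}\|v\|_{t,q'},\qquad u,v\in C_0^\infty(\R^n),
$$
holds if and only if $\L\in\mathcal C(s,t,p,q)$ and $\tilde\L\in\mathcal C(t,s,q',p')$.
\end{theorem}

\begin{proof}
The right-hand side of \eqref{poly} equals $\rho^{|\gamma|-s_1+n/q}$. So the proof of Proposition~\ref{local} gives (a), (b) and (c$_0$) for the triple $(s_1,t,q)$, under either of the two assumptions. The sign of $s$ played no role in Proposition~\ref{para} and Lemma~\ref{orders}, so both apply to this triple. Their error terms are controlled by $\|u\|_{s_1,q}$, and $\|u\|_{s_1,q}\lesssim\|u\|_{s,p}$ by Sobolev's inequality. The same applies to $\tilde\L$, since $q'<p'$. Corollary~\ref{sep} holds for every pair of exponents, so the proof of Theorem I goes through.
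\end{proof}

If $s-k<n/p$, the trace theorem of D.~R. Adams (\cite{AH}, Sec.~7.2) shows that \eqref{traceq} is equivalent to
$$
\int_{B_\rho(x)}|\Gamma_\alpha|^q\,dy\le C\rho^{\,q(n/p-s+k)},\qquad|\alpha|=k,
$$
for all $x$ and all scales $\rho$. For $q<p$, Corollary~\ref{sep} still separates the two paraproducts, but we do not derive conditions on the coefficients in that case.

\end{document}
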